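\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand\Q{{\mathbb Q}}
\newcommand\bx{{\mathbf x}}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ind}{ind}

\begin{document}

\title[The conjugacy problem and the FFTP]{The conjugacy problem in groups
with the falsification by fellow traveler property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the conjugacy problem is solvable in every group with the
falsification by fellow traveler property, and more generally in every group
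acting properly and cocompactly on a graph with that property. We also show
that conjugator length is at most exponential in these groups, and that
centralizers of elements are finitely generated and undistorted. The main step
is a homological finite-dimensionality theorem for such graphs.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

Algorithms for finitely generated groups often rest on a supply of paths in
the Cayley graph that stay close to one another. In this paper we solve the
conjugacy problem under a widely used hypothesis of this kind, the
falsification by fellow traveler property (FFTP).

The FFTP was introduced by Neumann and Shapiro \cite{NS}, following ideas of
Cannon \cite{Cannon}. It implies that the geodesic words form a regular
language and that the growth series is rational. For suitable generating sets
it holds in word hyperbolic, virtually abelian and geometrically finite
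hyperbolic groups \cite{NS}, in Garside groups \cite{Holt}, in Artin groups of
large type \cite{HR}, in Dyer groups, which include the Coxeter groups
\cite{Howarth}, and in groups hyperbolic relative to virtually abelian
subgroups \cite{AC}. Elder \cite{Elder} proved that a group with the FFTP is
of type $F_3$ and has at most quadratic Dehn function, so its word problem is
solvable. As far as we know, it has remained open whether its conjugacy
problem must be solvable. The known solutions use additional structure, such
as a biautomatic structure \cite{GS}, a bicombing \cite{AB}, or the bounded
conjugacy diagrams of Antol\'{\i}n and Ciobanu \cite{AC}.

We first fix our notation. The graphs $\Gamma$ that we study are connected and
simplicial, with bounded degree. We identify $\Gamma$ with its vertex set, and
write $d$ for its metric, $B(x,r)$ for the closed ball of radius $r$ about
$x$, and $N_r(A)$ for the closed $r$-neighborhood of a set $A$. The
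{\em interval} between vertices $x$ and $y$ is
\[ I(x,y):=\{p \mid d(x,p)+d(p,y)=d(x,y)\}. \]
A {\em path} of length $l$ is a sequence $(p_0,\ldots,p_l)$ in which
consecutive vertices are adjacent, and we put $p_i:=p_l$ for $i>l$. Two paths
$(p_i)$ and $(q_i)$ {\em $K$-fellow travel} if $d(p_i,q_i)\le K$ for all $i$.
The graph has the {\em FFTP}, with constant $K$, if every path that is not a
geodesic $K$-fellow travels a shorter path with the same endpoints.

Generating sets are finite, closed under inversion, and do not contain the
identity. For $G=\langle X\rangle$ we write $|g|$ for the word length of $g$.
A group has the FFTP if one of its Cayley graphs does.

Our main result, Theorem~\ref{thm:main}, concerns any group
$G=\langle X\rangle$ acting properly and cocompactly on a graph with the FFTP.
It provides a constant $C$ such that, whenever $g^{-1}ug=v$, we can write
$g=x_1\cdots x_k$ with $x_i\in X$ and
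\[ |(x_1\cdots x_i)^{-1}\,u\,(x_1\cdots x_i)|\le C(|u|+|v|+1)
   \qquad\text{for all } i. \]
This solves the conjugacy problem for $G$. Table~\ref{table} lists the
consequences beside their counterparts for biautomatic groups.

\begin{table}[ht]
\begin{tabular}{|l|c|c|}
\hline
Property & Biautomatic & FFTP\\ \hline\hline
at most quadratic Dehn function & \cite{ECHLPT} & \cite{Elder}\\ \hline
solvable conjugacy problem & \cite{GS} & Cor.~\ref{cor:conj}\\ \hline
at most exponential conjugator length & \cite{GS} & Cor.~\ref{cor:conj}\\ \hline
centralizers of elements finitely generated & \cite{GS} &
  Cor.~\ref{cor:cent}\\ \hline
centralizers of elements undistorted & \cite{GS} & Cor.~\ref{cor:cent}\\ \hline
\end{tabular}
\bigskip
\caption{Consequences of biautomaticity and of the FFTP}\label{table}
\end{table}

In a biautomatic group the normal form path from $1$ to $g$ stays close to its
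translate by $u$, and the displayed inequality follows at once. The FFTP tells
us only that the translate of a geodesic from $1$ to $g$ stays close to
{\em some} geodesic from $1$ to $g$. What is needed is therefore a fixed point
theorem. We obtain one from a trace argument, which requires a form of finite
dimensionality. Finite combinatorial dimension is taken as an extra hypothesis
in the work of Haettel and Osajda on elliptic actions on these graphs
\cite[Theorem~A]{HO}. We shall derive the homological form that we need from
the FFTP alone.

Section~\ref{sec:chains} contains the combinatorial fact on which everything
else depends. As a base point moves along a geodesic towards a vertex $y$, the
shape of its distance function near $y$ changes from time to time.
Proposition~\ref{prop:chains} bounds the number of changes, even if we inspect
a larger ball about $y$ after each of them.

In Section~\ref{sec:models} we prove the finite-dimensionality result,
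Theorem~\ref{thm:model}. We cut the graph along a tree of geodesics, cut the
resulting boundaries along further trees at larger scales, and so on;
Proposition~\ref{prop:chains} makes the process stop. Repeated decomposition at
increasing scales comes from the theory of finite decomposition complexity
\cite{GTY,DZ}. The principle that a hierarchy of decompositions, together with
a resolution of finite type, forces finite dimension goes back to Kropholler
\cite{Kropholler}.

Section~\ref{sec:lenses} uses Proposition~\ref{prop:chains} again, to fill
small cycles by small chains inside an intersection of two balls. In
Section~\ref{sec:fixed} we combine these results to show that the vertices
moved a short distance by an automorphism are coarsely connected
(Theorem~\ref{thm:fixed}). The argument is a chain-level version of the
continuation of the fixed point index, as in Browder \cite{Browder}.
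Section~\ref{sec:conj} deduces the results on groups, and applies them to
groups acting on weakly modular graphs.

The constant $C$ comes from a compactness argument, and we do not estimate it.
Our methods leave open whether every group with the FFTP is biautomatic, or
even automatic.

\section{Cones and chains}\label{sec:chains}

Throughout Sections \ref{sec:chains}--\ref{sec:fixed}, $\Gamma$ is a graph
with the FFTP, with integer constant $K\ge1$. In these sections the FFTP is
used only through the next lemma.

\begin{lemma}\label{lem:move}
Let $a,b,p$ be vertices, and let $l\ge d(a,b)$ and $c\ge0$ be integers with
$d(a,p)+d(p,b)\le l+c$. Then there is a vertex $p'$ with $d(p,p')\le Kc$ and
$d(a,p')+d(p',b)\le l$.
\end{lemma}

\begin{proof}
Take a path from $a$ to $b$ through $p$ of length at most $l+c$. As long as
its length exceeds $l$ it is not a geodesic, and we replace it by a shorter
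$K$-fellow traveler. After at most $c$ replacements the path has length at
most $l$, and it passes within $Kc$ of $p$.
\end{proof}

For vertices $x,y$ put
\[ h_{x,y}(q):=d(x,q)-d(x,y), \qquad \Cone(x,y):=\{q\mid y\in I(x,q)\}. \]
The following is the well-known finiteness of the number of cone types; see
\cite{Cannon,NS} for Cayley graphs and Lang \cite{Lang} for general graphs.

\begin{lemma}\label{lem:cones}
There is an integer $N$ such that, for each vertex $y$, there are at most $N$
distinct sets $\Cone(x,y)$ with $x\in\Gamma$.
\end{lemma}

\begin{proof}
On $B(y,2K)$ the function $h_{x,y}$ takes integer values between $-2K$ and
$2K$. So it is enough to show that its restriction to this ball determines
$\Cone(x,y)$.

Suppose that $h_{x,y}$ and $h_{x',y}$ agree on the ball, and that $q$ is a
vertex of $\Cone(x,y)\setminus\Cone(x',y)$ nearest to $y$. Then $q\ne y$. The
vertex before $q$ on a geodesic from $y$ lies in $\Cone(x,y)$, and hence in
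$\Cone(x',y)$. Thus $d(x',y)+d(y,q)\le d(x',q)+2$, and Lemma~\ref{lem:move}
gives $p\in I(x',q)\cap B(y,2K)$. Now
\[ h_{x,y}(p)+d(p,q)=h_{x',y}(p)+d(p,q)=d(x',q)-d(x',y)<d(y,q). \]
So $d(x,q)<d(x,y)+d(y,q)$, contrary to $q\in\Cone(x,y)$.
\end{proof}

\begin{definition}\label{def:chain}
Let $\lambda=(\lambda_1,\lambda_2,\ldots)$ be a sequence of non-negative
integers. A sequence of vertices $(x_0,\ldots,x_m)$ is a
{\em $\lambda$-chain of length $m$} for the vertex $y$ if, for $1\le i\le m$,
\begin{itemize}
\item[(i)] $x_i\in I(x_{i-1},y)$, and
\item[(ii)] $x_i\notin I(x_{i-1},q_i)$ for some $q_i\in B(y,\lambda_i)$.
\end{itemize}
\end{definition}

In the next result the sequence $\lambda$ may grow arbitrarily fast.

\begin{proposition}\label{prop:chains}
For every sequence $\lambda$ there is an integer $M$ such that no vertex has a
$\lambda$-chain of length $M$ or more.
\end{proposition}

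\begin{proof}
Given a $\lambda$-chain of length $m$ for $y$, with vertices $q_j$ as in (ii),
put
\[ a_{ij}:=h_{x_i,y}(q_j)\qquad(0\le i\le m,\ 1\le j\le m). \]
By (i), the vertices $x_0,\ldots,x_m,y$ lie in this order on a geodesic. So
for $i\le k$ we have
\[ a_{kj}-a_{ij}=d(x_i,x_k)+d(x_k,q_j)-d(x_i,q_j). \]
This is non-negative, and it is zero exactly when $q_j\in\Cone(x_i,x_k)$.
Hence the array of integers $(a_{ij})$ has the following properties, the last
by Lemma~\ref{lem:cones}.
\begin{itemize}
\item[(a)] $|a_{ij}|\le\lambda_j$.
\item[(b)] $a_{ij}$ is non-decreasing in $i$, and $a_{j-1,j}<a_{jj}$.
\item[(c)] For each $k$ and each finite set $J$ of columns, there are at most
$N$ distinct sets $J_i:=\{j\in J\mid a_{ij}=a_{kj}\}$ with $0\le i\le k$.
\end{itemize}

Suppose that there are arbitrarily long $\lambda$-chains. By (a) and a
diagonal argument, there is a sequence of their arrays along which every entry
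is eventually defined and constant. The limit is an infinite array satisfying
(a), (b) and (c). Each of its columns is eventually constant. Let $t(j)$ be
the first row in which column $j$ takes its final value. Then $t(j)\ge j$ by
(b), so we can choose $J=\{j_1,\ldots,j_N\}$ with
$0<t(j_1)<\cdots<t(j_N)$. Take $k:=t(j_N)$. Then $j_r\in J_i$ if and only if
$i\ge t(j_r)$. Thus $J_0,J_{t(j_1)},\ldots,J_{t(j_N)}$ are $N+1$ distinct
sets, contradicting (c).
\end{proof}

\section{Finite-dimensional models}\label{sec:models}

In this section we replace the finite subsets of $\Gamma$ by simplicial
complexes of bounded dimension, keeping control of their homology. We need two
preparatory lemmas, one on trees and one on joins.

\subsection{Trees of geodesics}

Fix a total order on the vertices of $\Gamma$. The {\em least geodesic} from
$x$ to $y$ is the one that comes first lexicographically, as a sequence of
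vertices. Initial segments of least geodesics are least geodesics. So the
least geodesics starting at $x$ form a spanning tree $T_x$ of $\Gamma$.

The argument below is essentially the one by which the FFTP implies its
shortlex version; see Asencio-Mart\'{\i}n and L\'opez-Larios \cite{AL}.

\begin{lemma}\label{lem:tree}
Let $y\ne y'$, and let $v$ be a vertex of the path joining them in $T_x$. Then
some vertex $w\in B(v,2K+1)$ lies in exactly one of $I(x,y)$ and $I(x,y')$.
\end{lemma}

\begin{proof}
Choose an edge of the path containing $v$, and let $v_1$ be its end farther
from $x$. After interchanging $y$ and $y'$ if necessary, the least geodesic
$(p_i)$ from $x$ to $y$ passes through $v_1$, and the least geodesic $(p'_i)$
from $x$ to $y'$ does not. If $v_1\notin I(x,y')$, take $w:=v_1$.

Otherwise $(p_0,\ldots,v_1)$ extends to a geodesic ending at $y'$. Comparing
this with $(p'_i)$, we find an index $1\le i\le d(x,v_1)$ such that
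$p'_j=p_j$ for $j<i$ and $p'_i<p_i$. Then
\[ d(p'_i,v_1)+d(v_1,y')\le 1+d(p_{i-1},y')=d(p'_i,y')+2. \]
By Lemma~\ref{lem:move} there is $w\in I(p'_i,y')$ with $d(v_1,w)\le2K$. So
$w\in I(x,y')$, and some geodesic from $x$ to $w$ begins with
$p'_0,\ldots,p'_i$. If $w$ were in $I(x,y)$, this geodesic would extend to a
geodesic from $x$ to $y$ preceding the least one. Hence $w\notin I(x,y)$.
\end{proof}

\subsection{Joins}

All homology has coefficients in $\Q$. A complex is {\em acyclic} if it is
non-empty and its reduced homology vanishes. For an integer $e\ge0$, we say
that a finite simplicial complex $E$ has {\em height at most $e$} if
$\widetilde H_k(E)=0$ for all $k\ge e$. So height at most $0$ means empty or
acyclic. For the join $E*E'$, with the conventions $E*\emptyset=E$ and
$\widetilde H_{-1}(\emptyset)=\Q$, we have
\[ \widetilde H_k(E*E')\cong\bigoplus_{i+j=k-1}
   \widetilde H_i(E)\otimes\widetilde H_j(E'). \]
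Hence, if $E$ and $E'$ have heights at most $e$ and $e'$, then $E*E'$ has
height at most $e+e'$.

\begin{lemma}\label{lem:joins}
Let $F$ be a finite forest, and let $E_v$, for the vertices $v$ of $F$, be
disjoint non-empty finite simplicial complexes. Let $D$ be the union of the
$E_v$ and of the joins $E_v*E_{v'}$ for the edges $vv'$ of $F$.
\begin{itemize}
\item[(i)] If every $E_v$ has height at most $e$, then $D$ has height at most
$2e+2$.
\item[(ii)] If $F$ is a tree and every $E_v$ is acyclic, then $D$ is acyclic.
\end{itemize}
\end{lemma}

\begin{proof}
Let $D^0$ be the disjoint union of the $E_v$. A simplex of $D$ outside $D^0$
is the union of non-empty simplices of $E_v$ and $E_{v'}$ for a unique edge
$vv'$. Thus
\[ H_k(D,D^0)\cong\bigoplus_{vv'}\ \bigoplus_{i+j=k-1}
   H_i(E_v)\otimes H_j(E_{v'}). \]
In case (i) we have $H_i(E_v)=0$ for $i>e$. So $H_k(D,D^0)$ and $H_k(D^0)$
vanish for $k\ge2e+2$, and hence so does $H_k(D)$.

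For (ii) we use induction on the number of edges. If $v$ is a leaf with
neighbor $v'$, then $D$ is the union of $E_v*E_{v'}$ and the complex belonging
to $F\setminus\{v\}$. These meet in $E_{v'}$, and all three complexes are
acyclic. The Mayer--Vietoris sequence completes the proof.
\end{proof}

\subsection{The construction}

\begin{definition}\label{def:model}
A {\em model} on a set $Y\subseteq\Gamma$ assigns a finite simplicial complex
$D(A)$ to each finite $A\subseteq Y$, and a {\em label} in $Y$ to each vertex
of the union of these complexes, so that
\begin{itemize}
\item[(i)] $D(A)$ is a subcomplex of $D(A')$ whenever $A\subseteq A'$;
\item[(ii)] the labels of the vertices of $D(A)$ lie in $A$;
\item[(iii)] $D(A)$ is non-empty whenever $A$ is.
\end{itemize}
\end{definition}

\begin{theorem}\label{thm:model}
For every sequence of integers $0\le s_1\le s_2\le\cdots$ there are an integer
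$n$ and a model $D$ on $\Gamma$ such that $\dim D(A)\le n$ for all $A$ and,
for every $k\ge0$,
\[ \diam A\le s_{k+1}\quad\Longrightarrow\quad \widetilde H_k(D(A))=0. \]
\end{theorem}

\begin{proof}
Let $\mu$ bound the number of vertices in a ball of radius $2K+1$. Define
\[ e_0:=0,\qquad e_{i+1}:=2\mu e_i+2,\qquad \lambda_{i+1}:=s_{e_{i+1}}
   \qquad(i\ge0). \]
The sequence $\lambda$ is non-decreasing. Let $M$ be given by
Proposition~\ref{prop:chains}. For a sequence of vertices
$\bx=(x_0,\ldots,x_j)$, which we say has {\em level} $j$, let $Y(\bx)$ be the
set of vertices for which $\bx$ is a $\lambda$-chain. Write $\bx w$ for the
sequence obtained by appending $w$. Then $Y(\bx w)\subseteq Y(\bx)$. At level
$0$ we have $Y(\bx)=\Gamma$, and at levels $M$ and above $Y(\bx)$ is empty.

We define a model $D_\bx$ on each $Y(\bx)$ by downward induction on the level.
At levels $M$ and above, put $D_\bx(\emptyset):=\emptyset$. Now let $\bx$ have
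level $j<M$, and let $A\subseteq Y(\bx)$ be finite. Let $F(A)$ be the union of
the paths in $T_{x_j}$ joining those pairs $y,y'\in A$ that satisfy
$d(y,y')\le\lambda_{j+1}$. We allow $y=y'$, so $F(A)$ is a finite forest
containing $A$. For each vertex $v$ of $F(A)$, let $E_v(A)$ be the join of
\begin{itemize}
\item a copy of $D_{\bx w}(A\cap Y(\bx w))$ for each $w\in B(v,2K+1)$, and
\item if $v\in A$, one further vertex, with label $v$.
\end{itemize}
The vertices of the copies are tagged with $(v,w)$, and keep their labels. Let
$D_\bx(A)$ be the complex built from $F(A)$ and the $E_v(A)$ as in
Lemma~\ref{lem:joins}.

We must check that $E_v(A)$ is non-empty. This is clear if $v\in A$. Otherwise
$v$ lies on the path in $T_{x_j}$ between distinct $y,y'\in A$ with
$d(y,y')\le\lambda_{j+1}$. By Lemma~\ref{lem:tree}, and after interchanging
$y$ and $y'$ if necessary, some $w\in B(v,2K+1)$ lies in $I(x_j,y)$ but not in
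$I(x_j,y')$. Then $\bx w$ is a $\lambda$-chain for $y$, with $q_{j+1}=y'$. So
$A\cap Y(\bx w)$ is non-empty, and hence so is $E_v(A)$.

Both $F(A)$ and $E_v(A)$ increase with $A$, and it follows that $D_\bx$ is a
model. By downward induction, at level $j\le M$ each simplex has at most
$e_{M-j}$ vertices.

Next we claim that
\begin{equation}\label{eq:height}
\begin{gathered}
\text{if $\bx$ has level $j\le i$ and $\diam A\le\lambda_{i+1}$,}\\
\text{then $D_\bx(A)$ has height at most $e_{i-j}$.}
\end{gathered}
\end{equation}
This holds when $A$ is empty, and in particular when $j\ge M$. We use downward
induction on $j$, and assume that $A$ is non-empty.

If $i=j$, then $F(A)$ is a tree. Since $\diam A\le\lambda_{j+2}$, each factor
of $E_v(A)$ has height at most $0$ by induction. So the non-empty complex
$E_v(A)$ is acyclic, and Lemma~\ref{lem:joins}(ii) applies. If $i>j$, then by
induction each $D_{\bx w}(A\cap Y(\bx w))$ has height at most $e_{i-j-1}$. So
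$E_v(A)$ has height at most $\mu e_{i-j-1}$, and Lemma~\ref{lem:joins}(i)
applies. This proves \eqref{eq:height}.

Finally, take $D:=D_\bx$ for any $\bx$ of level $0$, and $n:=e_M$. Given $k$,
choose $i$ with $e_i\le k<e_{i+1}$. If $\diam A\le s_{k+1}$, then
$\diam A\le\lambda_{i+1}$. So $D(A)$ has height at most $e_i$, and
$\widetilde H_k(D(A))=0$.
\end{proof}

\section{Filling cycles in lenses}\label{sec:lenses}

A {\em lens} is a non-empty set of the form $B(a,\alpha)\cap B(b,\beta)$,
where $\alpha,\beta\ge0$ are integers. Such an intersection is non-empty
exactly when $\alpha+\beta\ge d(a,b)$, and every ball is a lens. In this
section we construct a chain complex in which all lenses are uniformly locally
acyclic.

\begin{lemma}\label{lem:lens}
Let $L=B(a,\alpha)\cap B(b,\beta)$ be a lens, and let $c\ge0$ be an integer.
Then $B(a,\alpha)\cap B(b,\beta+c)\subseteq N_{(2K+1)c}(L)$.
\end{lemma}

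\begin{proof}
Let $p$ lie in the left-hand side. By Lemma~\ref{lem:move} there is $p'$ with
$d(p,p')\le Kc$ and $d(a,p')+d(p',b)\le\alpha+\beta$. If
$d(b,p')=\beta+\delta$ with $\delta>0$, then $\delta\le(K+1)c$ and
$d(a,p')\le\alpha-\delta$. Moving $\delta$ steps from $p'$ towards $b$ then
brings us into $L$. The case $d(a,p')>\alpha$ is treated in the same way, and
in the remaining case $p'\in L$.
\end{proof}

\begin{definition}\label{def:supported}
A {\em supported complex} is a chain complex $Q$ of $\Q$-vector spaces in
degrees $0,1,2,\ldots$, with a homogeneous basis whose elements are called
{\em cells}. Each cell $\sigma$ has a finite non-empty {\em support}
$\supp\sigma\subseteq\Gamma$, and we require that
\begin{itemize}
\item[(i)] the support of a $0$-cell is a single vertex;
\item[(ii)] the cells occurring in $\partial\sigma$ have support in
$\supp\sigma$;
\item[(iii)] the boundary of a $1$-cell has coefficient sum zero.
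\end{itemize}
\end{definition}

The support of an element of $Q$ is the union of the supports of the cells
occurring in it. We write $Q(A)$ for the subcomplex of elements with support
in $A$, and $Q_{\le k}$ for the part in degrees at most $k$. By convention, a
{\em $0$-cycle} has coefficient sum zero, and chain maps preserve coefficient
sums in degree $0$. A linear map $f$ has {\em propagation at most $\rho$} if
$\supp f\sigma\subseteq N_\rho(\supp\sigma)$ for every cell $\sigma$. Bounds
on propagation add under composition.

A sequence of integers $0=s_0\le s_1\le\cdots$ gives a supported complex $P$
as follows. There is one $0$-cell for each vertex. Once $P_{\le k}$ has been
defined, we consider each non-empty set $A$ with $\diam A\le s_{k+1}$, and
choose a basis for the space of $k$-cycles of $P(A)$. For each element of this
basis we add a $(k+1)$-cell with that boundary and with support $A$. Thus
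$k$-cells have supports of diameter at most $s_k$, and
\begin{equation}\label{eq:attach}
\text{if $\diam A\le s_{k+1}$, then every $k$-cycle of $P(A)$ bounds in $P(A)$.}
\end{equation}
For finite $A$, the complex $P(A)$ has finitely many cells in each degree. For
a single vertex $y$, the only cell of $P(\{y\})$ is its $0$-cell.

We shall choose the $s_k$ so that the following two statements hold. Both
depend only on $P_{\le k+1}$.
\begin{itemize}
\item[$(\mathrm R_k)$] There is an integer $\rho$ with the following property.
For all lenses $L,L'$ with $L\subseteq L'\subseteq N_{4K+2}(L)$, there are a
chain map $\Phi:P_{\le k}(L')\to P(L)$, equal to the identity on
$P_{\le k}(L)$, and a linear map $H:P_{\le k}(L')\to P(L')$ of degree one,
both of propagation at most $\rho$, such that
$1-\Phi=\partial H+H\partial$.
\item[$(\mathrm F_k)$] For every integer $r\ge0$ there is an integer $R$ such
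that, for every lens $L$ and every $y\in L$, each $k$-cycle of
$P(L\cap B(y,r))$ bounds in $P(L\cap B(y,R))$.
\end{itemize}

\begin{lemma}\label{lem:extend}
Suppose that $P_{\le k}$ has been defined, and that $(\mathrm F_j)$ holds for
all $j<k$. For every $r$ there is a $\rho$ with the following property. Let
$L$ be a lens, and let $Q$ be a supported complex whose cells of degree at
most $k$ have supports of diameter at most $r$, contained in $N_r(L)$. Then
there is a chain map $\Phi:Q_{\le k}\to P(L)$ of propagation at most $\rho$.
If $Q=P(L')$ with $L'\supseteq L$, we can take $\Phi$ to be the identity on
$P_{\le k}(L)$.
\end{lemma}

\begin{proof}
Send each $0$-cell to the $0$-cell at a nearest vertex of $L$. Suppose that
$\Phi$ has been defined up to degree $j<k$, with propagation at most $\rho_j$.
Let $\sigma$ be a $(j+1)$-cell, and choose $y\in L$ within $r$ of
$\supp\sigma$. Then $\Phi\partial\sigma$ is a $j$-cycle of
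$P(L\cap B(y,2r+\rho_j))$. Let $\Phi\sigma$ be a filling of it given by
$(\mathrm F_j)$. The resulting bound $\rho_{j+1}$ does not depend on $L$ or
$Q$. For the last assertion, use $\Phi\sigma:=\sigma$ whenever $\sigma$ is a
cell of $P(L)$.
\end{proof}

\begin{proposition}\label{prop:fill}
The sequence $(s_k)$ can be chosen so that $(\mathrm R_k)$ and $(\mathrm F_k)$
hold for every $k\ge0$.
\end{proposition}

\begin{proof}
Suppose that $P_{\le k}$ has been defined, and that $(\mathrm F_j)$ holds for
$j<k$. We first choose $s_{k+1}$ and prove $(\mathrm R_k)$.

Let $L\subseteq L'$ be as in $(\mathrm R_k)$. Lemma~\ref{lem:extend} supplies
$\Phi$. We define $H$ by induction on the degree $j\le k$. For a $j$-cell
$\sigma$ of $P(L')$, choose $y\in\supp\sigma$. Then
$\sigma-\Phi\sigma-H\partial\sigma$ is a $j$-cycle of $P(L'\cap B(y,r_j))$,
where $r_j$ does not depend on $L$, $L'$ or $\sigma$. If $j<k$, let $H\sigma$
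be a filling given by $(\mathrm F_j)$. Now put
$s_{k+1}:=\max\{s_k,2r_k\}$, and define $P_{\le k+1}$. If $j=k$, then
\eqref{eq:attach} provides a filling $H\sigma$ in $P(L'\cap B(y,r_k))$. This
proves $(\mathrm R_k)$; let $\rho$ be its constant.

To prove $(\mathrm F_k)$, let $L=B(a,\alpha)\cap B(b,\beta)$, let $y\in L$,
and let $z$ be a $k$-cycle of $P(L\cap B(y,r))$. We shrink $L$ to $y$ by
moving the center of the second ball. Let $(b_0,\ldots,b_l)$ be a geodesic
from $b$ to $y$. Then $l\le\beta$, and as usual $b_t=y$ for $t\ge l$. Put
\[ L_t:=B(a,\alpha)\cap B(b_t,\beta-t)\qquad(0\le t\le\beta). \]
These are lenses containing $y$, and
$L=L_0\supseteq L_1\supseteq\cdots\supseteq L_\beta=\{y\}$. Every vertex of
$L_t$ is within $\beta-t+1$ of $b_{t+1}$, so
$L_t\subseteq N_{4K+2}(L_{t+1})$ by Lemma~\ref{lem:lens}. Let $\Phi_t$ and
$H_t$ be given by $(\mathrm R_k)$ for the pair $L_{t+1}\subseteq L_t$.

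Define cycles $z_t\in P(L_t)$ by $z_0:=z$ and $z_{t+1}:=\Phi_tz_t$. Call $t$
{\em active} if $\supp z_t\not\subseteq L_{t+1}$. If $t$ is not active, then
$z_{t+1}=z_t$. Also $z_\beta=0$, since $P(\{y\})$ has no non-zero cycles.
Hence
\begin{equation}\label{eq:filling}
z=\partial\Big(\sum_{t\text{ active}}H_tz_t\Big).
\end{equation}

Let $t_1<\cdots<t_m$ be the active times less than $l$, and put
$\lambda_i:=r+(i-1)\rho$ for all $i\ge1$. The cycle $z_{t_i}$ has support in
$B(y,\lambda_i)$. So this ball contains a vertex $q_i$ of
$L_{t_i}\setminus L_{t_i+1}$, which satisfies
\[ d(b_{t_i},q_i)\le\beta-t_i\le d(b_{t_i+1},q_i). \]
Thus $b_{t_i+1}\notin I(b_{t_i},q_i)$, and consequently
$b_t\notin I(b_{t_i},q_i)$ for all $t>t_i$. This shows that
$(b_{t_1},\ldots,b_{t_m},y)$ is a $\lambda$-chain of length $m$ for $y$. By
Proposition~\ref{prop:chains} we have $m<M$, where $M$ is determined by $r$
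and $\rho$.

So $z_t$ has support in $B(y,r+M\rho)$ for all $t\le l$. The same then holds
for $t>l$, by induction. Indeed, if $t\ge l$ is active, then
$\beta-t-1<r+M\rho$, and the whole of $L_{t+1}$ lies in that ball. Therefore
the filling \eqref{eq:filling} lies in $P(L\cap B(y,R))$, where
$R:=r+(M+1)\rho$.
\end{proof}

From now on $(s_k)$ and $P$ are fixed as in Proposition~\ref{prop:fill}, and
$n$ is the integer given by Theorem~\ref{thm:model} for this sequence.

\begin{corollary}\label{cor:theta}
There is an integer $\rho$ such that, for every ball $B$, there is a chain map
$\theta:P_{\le n+1}(B)\to P(B)$ of propagation at most $\rho$ that is zero in
degree $n+1$.
\end{corollary}

\begin{proof}
Let $D$ be the model from Theorem~\ref{thm:model}. Let $Q$ be the oriented
chain complex of the union of the $D(A)$, over all $A\subseteq B$ with
$\diam A\le s_{n+1}$. We make $Q$ a supported complex by taking the support of
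a simplex to be the set of labels of its vertices. These supports lie in $B$
and have diameter at most $s_{n+1}$, and $Q$ is zero in degree $n+1$.

We construct a chain map $\varphi:P_{\le n+1}(B)\to Q$ taking each cell
$\sigma$ to a chain in $D(\supp\sigma)$. The $0$-cell at $y$ is sent to a
vertex of $D(\{y\})$. If $\sigma$ is a $(k+1)$-cell, then
$\varphi\partial\sigma$ is a $k$-cycle in $D(\supp\sigma)$. It bounds there
because $\supp\sigma$ has diameter at most $s_{k+1}$, and we let
$\varphi\sigma$ be a filling. So $\varphi$ has propagation $0$. Now compose
$\varphi$ with the chain map $Q\to P(B)$ given by Lemma~\ref{lem:extend}.
\end{proof}

\section{Almost fixed vertices of automorphisms}\label{sec:fixed}

For an automorphism $u$ of $\Gamma$ and $r\ge0$, let $\Gamma(u,r)$ be the
subgraph induced on the vertices $p$ with $d(p,up)\le r$. This subgraph need
not be connected, but we now show that its components are joined up after a
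linear increase in $r$.

\begin{theorem}\label{thm:fixed}
There is a constant $C_0$, depending only on $\Gamma$, with the following
property. Let $u$ be an automorphism of $\Gamma$, let $m\ge0$ be an integer,
and let $a,b\in\Gamma(u,m)$. Then $a$ and $b$ lie in the same component of
$\Gamma(u,C_0(m+1))$. Moreover, for each integer $t$ with $0\le t\le d(a,b)$,
this component contains a vertex of $I(a,b)$ at distance $t$ from $a$.
\end{theorem}

\begin{proof}
Fix an integer $\rho\ge1$ that serves both in $(\mathrm R_{n+1})$ and in
Corollary~\ref{cor:theta}. Put
\[ c:=m+\rho,\qquad r_0:=(2c+1)\rho,\qquad r:=2r_0+\rho+3s_{n+1}. \]
Then $m\le r\le C_0(m+1)$ for a suitable $C_0$ depending only on $\Gamma$. Let
$Z$ be the component of $\Gamma(u,r)$ containing $a$. We shall attach to each
lens between $a$ and $b$ an index, which counts the fixed points in $Z$, and
show that it does not depend on the lens.

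Put $l:=d(a,b)$ and $L(\alpha,\beta):=B(a,\alpha)\cap B(b,\beta)$. We consider
the lenses $L=L(\alpha,\beta)$ with $\alpha,\beta\le l\le\alpha+\beta$, each
taken together with its pair of radii, and write
$L^+:=L(\alpha+c,\beta+c)$. Let $\theta$ be given by
Corollary~\ref{cor:theta} for the ball $B(a,l)$, which contains all these $L$.
By \eqref{eq:attach} and induction on the degree, there is a chain map
$u_*:P\to P$ with $\supp u_*\sigma\subseteq u(\supp\sigma)$ for every cell
$\sigma$. The chain map $f:=u_*\theta$ is zero in degree $n+1$, and
\[ \supp f\sigma\subseteq N_\rho(u(\supp\sigma)). \]
Since $u$ moves $a$ and $b$ by at most $m$, it follows that $f$ maps
$P_{\le n+1}(L)$ into $P(L^+)$.

Write $\langle z,\sigma\rangle$ for the coefficient of the cell $\sigma$ in
$z$. Put $\chi(\sigma):=1$ if $\supp\sigma\subseteq Z$, and $\chi(\sigma):=0$
otherwise. For a chain map $\Psi:P_{\le n+1}(L^+)\to P(L)$, define
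\[ \tr_L(\Psi):=\sum_\sigma(-1)^{\deg\sigma}\,\chi(\sigma)\,
   \langle\Psi f\sigma,\sigma\rangle, \]
where $\sigma$ runs over the finitely many cells of $P_{\le n+1}(L)$.

\smallskip
{\em Step 1: homotopy invariance.}
Let $\Psi,\Psi'$ be two such chain maps. Suppose that
$\Psi-\Psi'=\partial W+W\partial$ in degrees at most $n$, where
$W:P_{\le n}(L^+)\to P(L)$ has degree one and propagation at most $2r_0$. We
claim that $\tr_L(\Psi)=\tr_L(\Psi')$.

Define $S$ on $P_{\le n+1}(L)$ to be $Wf$ in degrees at most $n$, and zero in
degree $n+1$. In degree $n+1$ both $f$ and $f\partial=\partial f$ vanish. So
$(\Psi-\Psi')f=\partial S+S\partial$ on the whole of $P_{\le n+1}(L)$, and
\[ \tr_L(\Psi)-\tr_L(\Psi')=\sum_{\sigma,\tau}(-1)^{\deg\sigma}
   \big(\chi(\sigma)-\chi(\tau)\big)\,
   \langle S\sigma,\tau\rangle\,\langle\partial\tau,\sigma\rangle, \]
where the sum is over cells of $P_{\le n+1}(L)$ with
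$\deg\tau=\deg\sigma+1$. If
$\langle S\sigma,\tau\rangle\langle\partial\tau,\sigma\rangle\ne0$, then
\[ \supp\sigma\subseteq\supp\tau\subseteq N_{2r_0+\rho}(u(\supp\sigma)). \]
As $\supp\tau$ has diameter at most $s_{n+1}$, each of its vertices is moved
at most $2r_0+\rho+s_{n+1}$ by $u$. Each vertex on a geodesic between two of
them is then moved at most $r$. So $\supp\tau$ lies in a single component of
$\Gamma(u,r)$, and $\chi(\sigma)=\chi(\tau)$. This proves the claim.

\smallskip
{\em Step 2: the index of a lens.}
Call $\Psi:P_{\le n+1}(L^+)\to P(L)$ a {\em retraction} for $L$ if it is a
chain map of propagation at most $r_0$ that is the identity on
$P_{\le n+1}(L)$.

We can pass from $L^+$ to $L$ in $2c$ steps, each lowering one radius by $1$.
By Lemma~\ref{lem:lens}, $(\mathrm R_{n+1})$ applies at each step, and gives
maps $\Phi_i,H_i$ for $1\le i\le2c$. Put
\[ \Psi_L:=\Phi_{2c}\cdots\Phi_1,\qquad
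   H_L:=\sum_{i=1}^{2c}H_i\Phi_{i-1}\cdots\Phi_1. \]
Both have propagation at most $2c\rho$, and
$1-\Psi_L=\partial H_L+H_L\partial$. In particular $\Psi_L$ is a retraction.
If $\Psi$ is any retraction for $L$, then $\Psi\Psi_L=\Psi_L$, so in degrees
at most $n$ we have
\[ \Psi-\Psi_L=\Psi(1-\Psi_L)=\partial(\Psi H_L)+(\Psi H_L)\partial. \]
By Step 1, $\tr_L(\Psi)$ is the same for all retractions $\Psi$. We call this
number $\ind(L)$.

\smallskip
{\em Step 3: changing a radius.}
Let $L\subseteq L'$ be two of our lenses, where $L'$ is obtained from $L$ by
raising one radius by $1$. Let $\Phi$ and $H$ be given by
$(\mathrm R_{n+1})$ for this pair. Step 1, applied to $L'$ with
$W=H\Psi_{L'}$, gives
\[ \ind(L')=\tr_{L'}(\Psi_{L'})=\tr_{L'}(\Phi\Psi_{L'}). \]
The image of $\Phi\Psi_{L'}$ lies in $P(L)$, so only cells of $P(L)$
contribute to the last sum. Moreover, the restriction of $\Phi\Psi_{L'}$ to
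$P_{\le n+1}(L^+)$ is a retraction for $L$. Hence $\ind(L')=\ind(L)$.

\smallskip
{\em Step 4: conclusion.}
Applying Step 3 to the inclusions
\[ L(t,l-t)\subseteq L(t+1,l-t)\supseteq L(t+1,l-t-1)\qquad(0\le t<l), \]
we find that all the lenses $L(t,l-t)$ have the same index. The lens $L(0,l)$
is $\{a\}$. Its complex has a single cell, which every chain map to that
complex fixes, and $a\in Z$. So the common index is $1$. In particular each
$L(t,l-t)$ meets $Z$. This set consists of the vertices of $I(a,b)$ at
distance $t$ from $a$, and for $t=l$ it is $\{b\}$.
\end{proof}

\section{Conjugacy and centralizers}\label{sec:conj}

In this section $G=\langle X\rangle$ acts properly and cocompactly on a graph
$\Gamma$ with the FFTP. The main example is a group with the FFTP acting on
the relevant Cayley graph. Fix a vertex $o$, and an integer $\delta$ such that
every vertex is within $\delta$ of the orbit $Go$. The map $g\mapsto go$ is a
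quasi-isometry. Note that, for $u,g\in G$,
\begin{equation}\label{eq:disp}
d(go,ugo)=d(o,g^{-1}ug\,o).
\end{equation}

\begin{theorem}\label{thm:main}
There is a constant $C$ such that, whenever $u,v,g\in G$ satisfy
$g^{-1}ug=v$, we can write $g=x_1\cdots x_k$ with $x_i\in X$ and
\[ |(x_1\cdots x_i)^{-1}\,u\,(x_1\cdots x_i)|\le C(|u|+|v|+1)
   \qquad(0\le i\le k). \]
\end{theorem}

\begin{proof}
Put $m:=\max\{d(o,uo),d(o,vo)\}$, which is at most a constant multiple of
$|u|+|v|$. By \eqref{eq:disp}, both $o$ and $go$ lie in $\Gamma(u,m)$. So
Theorem~\ref{thm:fixed} gives a path $(p_0,\ldots,p_l)$ from $o$ to $go$ in
$\Gamma(u,C_0(m+1))$. Choose $g_j\in G$ with $d(g_jo,p_j)\le\delta$, and put
$g_{-1}:=1$ and $g_{l+1}:=g$. Using \eqref{eq:disp} again, we have
\[ d(o,g_j^{-1}ug_j\,o)\le C_0(m+1)+2\delta,\qquad
   d(o,g_j^{-1}g_{j+1}\,o)\le2\delta+1. \]
So $|g_j^{-1}ug_j|$ is at most a constant multiple of $|u|+|v|+1$, and
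$|g_j^{-1}g_{j+1}|$ is bounded by a constant. Concatenating geodesic words for
the elements $g_j^{-1}g_{j+1}$ gives the required word.
\end{proof}

The counting arguments in the next two proofs are the familiar ones for
biautomatic and semihyperbolic groups \cite{GS,AB}.

\begin{corollary}\label{cor:conj}
The conjugacy problem for $G$ is solvable, and there is a constant $C'$ such
that any two conjugate elements $u,v$ are conjugate by an element of length at
most $2^{C'(|u|+|v|+1)}$. If $G$ itself has the FFTP, then its conjugacy
problem is solvable in nondeterministic linear space, and hence in exponential
time.
\end{corollary}

\begin{proof}
We first recall why the word problem is solvable \cite{Elder}. A closed path
of length $l>0$ in $\Gamma$ is not a geodesic, so it $K$-fellow travels a
shorter closed path. The two paths differ by at most $l$ loops of length at
most $2K+2$. So every closed path of length $l$ is filled by at most $l^2$
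such loops. By quasi-isometry invariance, $G$ is finitely presented with at
most quadratic Dehn function.

Given $u$ and $v$, form the finite graph whose vertices are the elements of
length at most $C(|u|+|v|+1)$, with $w$ joined to $x^{-1}wx$ for $x\in X$
whenever both are vertices. By Theorem~\ref{thm:main}, $u$ and $v$ are
conjugate if and only if they lie in the same component. We can construct this
graph using the solution to the word problem. It has at most exponentially
many vertices, and a shortest path in it from $u$ to $v$ gives a conjugator of
the stated length.

Now suppose that the Cayley graph for $X$ has the FFTP. A finite automaton can
check whether two words $K$-fellow travel and represent the same element. So
we can verify in linear space that a word represents the identity, by guessing
successively shorter fellow travelers until the empty word is reached. To
verify that $u$ and $v$ are conjugate, we guess a path in the finite graph one
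edge at a time, storing only words for the two ends of the current edge.
\end{proof}

\begin{corollary}\label{cor:cent}
For every $u\in G$, the centralizer $C_G(u)$ is finitely generated and
undistorted in $G$.
\end{corollary}

\begin{proof}
Put $m:=d(o,uo)$. Let $\nu$ be the number of elements $w\in G$ with
$d(o,wo)\le C_0(m+1)+2\delta$, and put $l_0:=\nu(2\delta+1)$. Let $U$ be the
finite set of elements $h\in C_G(u)$ with $d(o,ho)\le2l_0+2\delta$. We show by
induction on $l:=d(o,go)$ that each $g\in C_G(u)$ is a product of at most
$l+1$ elements of $U$. Both assertions follow from this.

If $l\le l_0$, then $g\in U$. Otherwise we apply Theorem~\ref{thm:fixed} to
$o$ and $go$. For each $t\le l$ it gives a vertex of $I(o,go)$ at distance $t$
from $o$ that $u$ moves by at most $C_0(m+1)$. Choose $g_t\in G$ with $g_to$
within $\delta$ of that vertex. By \eqref{eq:disp} there are at most $\nu$
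distinct elements $g_t^{-1}ug_t$. So there are multiples $t<t'\le l_0$ of
$2\delta+1$ for which $g_t^{-1}ug_t=g_{t'}^{-1}ug_{t'}$. The element
$h:=g_{t'}g_t^{-1}$ centralizes $u$, and $d(o,ho)\le t+t'+2\delta$, so
$h\in U$. Finally,
\[ d(o,h^{-1}go)\le d(o,g_to)+d(g_{t'}o,go)\le(t+\delta)+(l-t'+\delta)<l, \]
and the inductive hypothesis applies to $h^{-1}g$.
\end{proof}

We end with a class of examples. A graph is {\em weakly modular} if the
following holds for every vertex $x$: any two distinct vertices at distance
$j$ from $x$ that are adjacent, or have a common neighbor at distance $j+1$
from $x$, also have a common neighbor at distance $j-1$ from $x$. These graphs
are studied by Chalopin, Chepoi, Hirai and Osajda \cite{CCHO}. They include
the Helly graphs and the $1$-skeleta of CAT(0) cube complexes and of systolic
complexes.

\begin{corollary}\label{cor:wm}
A group acting properly and cocompactly on a weakly modular graph has solvable
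conjugacy problem.
\end{corollary}

\begin{proof}
We recall the standard verification of the FFTP. Let $(v_0,\ldots,v_l)$ be a
path that is not a geodesic, and let $(v_0,\ldots,v_j)$ be its longest
geodesic initial segment. Then $d(v_0,v_{j+1})$ is $j-1$ or $j$. In either
case $v_j$ has a neighbor $w_{j-1}$, at distance $j-1$ from $v_0$, that is
equal or adjacent to $v_{j+1}$.

Suppose that $w_i$ is a neighbor of $v_{i+1}$ at distance $i$ from $v_0$,
where $1\le i<j$. Then $w_i$ and $v_i$ have a common neighbor $w_{i-1}$ at
distance $i-1$ from $v_0$; when $w_i\ne v_i$, this is weak modularity. In this
way we obtain a geodesic $(w_0,\ldots,w_{j-1})$ starting at $v_0$. Continuing
it through $v_{j+1},\ldots,v_l$ gives a shorter path that $2$-fellow travels
the original one. Now apply Corollary~\ref{cor:conj}.
\end{proof}

\end{document}
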